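\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\renewcommand{\thepart}{\Roman{part}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\A}{\mathbb A}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\fr}{\mathfrak}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Mp}{\mathrm{Mp}}
\newcommand{\Ik}{\mathrm{Ik}}
\newcommand{\FJ}{\mathrm{FJ}}
\newcommand{\WF}{\mathrm{WF}}
\newcommand{\Irr}{\mathrm{Irr}}
\newcommand{\Hom}{\mathrm{Hom}}
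\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[CAP representations indexed by cusp forms on $\GL(2m)$]{The CAP representations indexed by cusp forms on $\GL(2m)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct liftings of Duke-Imamoglu-Ikeda type from the metaplectic group of rank $m$ to the metaplectic or symplectic group of rank $mn$, for all $m$ and $n$ and over every number field. They are indexed by quadratic forms of rank $n-1$, and apply to every cuspidal representation whose parameter is a cuspidal representation of $\GL_{2m}$. We prove that the lifts are irreducible and locally determined, establish their multiplicity formula, give a criterion for cuspidality, and relate their Fourier coefficients to central $L$-values. The case $m=1$ contains Yamana's multiplicity conjecture for Hilbert cusp forms of arbitrary weight and level.
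\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:1}

Fix a number field $F$ with ad\`ele ring $\A$ and a nontrivial character $\psi$ of $\A/F$. The quadratic character attached to $F(\sqrt d)/F$ is written $\chi_d$. Fix also an integer $m\geq1$. Let $W_n$ be a symplectic space of dimension $2mn$ and put $G_n=Sp(W_n)$. When $n$ is odd, a representation of $G_n$ or an automorphic form on $G_n$ always means a genuine one of the metaplectic double cover. For a representation $\rho$ of a general linear group we put $\rho[z]=\rho\otimes|\det|^z$. The symbols $\times$ and $\rtimes$ stand for normalized parabolic induction.

Let $\tau$ be an irreducible unitary cuspidal representation of $\GL_{2m}(\A)$ whose exterior square $L$-function has a pole at $s=1$. Each $\tau_v$ determines a finite packet $\Mp(\tau_v)$ of representations of $G_1(F_v)$. Its members $\sigma_v$ are labelled by the characters of a component group, and we write $\epsilon(\sigma_v)$ for the value of the label at $-1$. Gan and Ichino \cite{GI} proved that $\otimes'_v\sigma_v$ occurs in the discrete spectrum of $G_1$ with multiplicity
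\begin{equation}\label{eq:mult}
\frac12\Bigl(1+\varepsilon\bigl(\tfrac12,\tau\bigr)\prod_v\epsilon(\sigma_v)\Bigr).
\end{equation}
For $m=1$ this is due to Waldspurger \cite{Wa}.

Suppose for the moment that $m=1$, that $F$ is totally real, and that $\tau=\pi$ comes from a Hilbert cusp form. Thus at each real place $\pi_v$ is the discrete series $D_{2\kappa_v}$ of weight $2\kappa_v$, and we take $\psi_v(x)=e^{2\pi ix}$ there. The lifting of Ikeda \cite{Ik} and Ikeda-Yamana \cite{IY} leads from $\pi$ to cusp forms on $G_n$. For $n=2k+1$ Yamana \cite{Ya} introduced local representations $\Mp_n(\pi_v^\epsilon)$, where $\epsilon$ is the sign of a member $\sigma_v$ of $\Mp(\pi_v)$. At a finite place $\Mp_n(\pi_v^\epsilon)$ is the Langlands quotient of $\pi_v[k]\times\cdots\times\pi_v[1]\rtimes\sigma_v$. At a real place it is the lowest weight module $\fr D_{\kappa_v+n/2}$ of scalar weight $\kappa_v+\frac n2$ if $\epsilon=(-1)^k$, and its complex conjugate otherwise.

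\begin{conjecture}[{\cite[Conjecture 1.1]{Ya}}]\label{conj}
The multiplicity of $\otimes'_v\Mp_n(\pi_v^{\epsilon_v})$ in the space of cusp forms is $\frac12\bigl(1+\varepsilon(\frac12,\pi)\prod_v\epsilon_v\bigr)$.
\end{conjecture}

The main theorem of \cite{Ya} confirms this when $\pi$ has no supercuspidal component and all $\kappa_v$ exceed $\frac n2$. We remove these two hypotheses and, what is the main point, the hypothesis $m=1$. From now on $F$, $m$, $\tau$ and $n\geq1$ are arbitrary.

Let $\cA_n(\tau)$ be the part of the discrete spectrum of $G_n$ with parameter $\tau\boxtimes\nu_n$ for odd $n$, and $\tau\boxtimes\nu_n\boxplus1$ for even $n$. Here $\nu_n$ is the irreducible $n$-dimensional representation of $\mathrm{SL}_2(\C)$. A nondegenerate quadratic space $S$ of dimension $r\leq n$ gives a Fourier-Jacobi coefficient $\FJ_S$, which takes forms on $G_n$ to forms on $G_{n-r}$ (see Section \ref{sec:2}). For $m=1$ it is the classical coefficient of index $S$. Put
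\[\chi_{n,S}=\chi_d,\qquad d=(-1)^{\lfloor n/2\rfloor+\lfloor(n-r)/2\rfloor}\det S.\]

\begin{theorem}\label{thm:main}
To each $\sigma_v\in\Mp(\tau_v)$ and each quadratic space $S_v$ of dimension $n-1$ over $F_v$ one can attach an irreducible unitary representation $\Ik_{S_v}(\sigma_v)$ of $G_n(F_v)$, depending only on the local data, with the following properties.
\begin{enumerate}
\item The map $\sigma_v\mapsto\Ik_{S_v}(\sigma_v)$ is injective. If $S_v$ is split of dimension $2k$, then $\Ik_{S_v}(\sigma_v)$ is the Langlands quotient of $\tau_v[k]\times\cdots\times\tau_v[1]\rtimes\sigma_v$.
\item Let $S$ be a quadratic space of dimension $n-1$ over $F$, and let $\sigma=\otimes'_v\sigma_v$ with $\sigma_v\in\Mp(\tau_v)$. Then the multiplicity of
\[\Ik_S(\sigma)=\otimes'_v\Ik_{S_v}(\sigma_v)\]
in the discrete spectrum of $G_n$ is $\frac12\bigl(1+\varepsilon(\frac12,\tau)\prod_v\epsilon(\sigma_v)\bigr)$.
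\item When this number is $1$, the space of $\Ik_S(\sigma)$ lies in $\cA_n(\tau\otimes\chi_{n,S})$, and its coefficients $\FJ_S$ generate the space of $\sigma$. The coefficient $\FJ_S$ vanishes on every irreducible submodule of $\cA_n(\tau\otimes\chi_{n,S})$ which is not of this form.
\end{enumerate}
\end{theorem}

At a real place we say that $\tau_v$ is \emph{of discrete type} if $\tau_v=D_{2\kappa_1}\times\cdots\times D_{2\kappa_m}$ with positive integers $\kappa_i$, not necessarily distinct. The group $G_1(\R)$ has two classes of nondegenerate characters, which give the notions of $\la1\ra$-generic and $\la-1\ra$-generic representations.

\begin{theorem}\label{thm:cusp}
Assume that the multiplicity in Theorem \ref{thm:main} is $1$, and consider the following condition.
\begin{itemize}
\item[$(*)$] There are a real place $v$ and a sign $\delta$ such that $\tau_v$ is of discrete type, $\delta S_v$ is positive definite, and $\sigma_v$ is not $\la-\delta\ra$-generic.
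\end{itemize}
If $(*)$ holds, then $\Ik_S(\sigma)$ is cuspidal. The converse is true if $\tau$ is of discrete type at all real places and $S$ is isotropic at all other places. The last assumption is automatic for $n\geq6$.
\end{theorem}

Suppose that $\tau_v$ is of discrete type at one real place and that $S$ is definite there. Then $(*)$ holds for $S$ or for $-S$, so each cuspidal $\sigma$ with parameter $\tau$ has cuspidal lifts to $G_n$ for all $n$. If $m\geq2$ and $\sigma_v$ is holomorphic, then both signs are allowed.

\begin{corollary}\label{cor}
Conjecture \ref{conj} is true. So is its counterpart for odd orthogonal groups, Conjecture 1.3 of \cite{Ya}.
\end{corollary}

When $\dim B=n$, the coefficient $\FJ_B$ is a linear functional. It is the Whittaker coefficient if $n=1$, and the $B$th Fourier coefficient along the Siegel parabolic subgroup if $m=1$.

\begin{theorem}\label{thm:fourier}
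Let $B$ be a quadratic space of dimension $n$ over $F$. The functional $\FJ_B$ is nonzero on $\cA_n(\tau)$ if and only if $L(\frac12,\tau\otimes\chi_{n,B})\neq0$. In that case it is nonzero on exactly one irreducible submodule. This submodule has multiplicity one in the discrete spectrum. It is cuspidal if $B$ is definite at a real place where $\tau$ is of discrete type.
\end{theorem}

Let us compare these statements with earlier work. W.-W. Li \cite{Li} has expressed all discrete multiplicities for metaplectic groups in terms of local packets defined by character identities, and J. Chen \cite{Ch} has constructed the $p$-adic packets. Those papers leave the real packets of our parameters undetermined in general, and they do not address cuspidality or Fourier coefficients.

Our method is automorphic descent. Its use for constructing CAP representations goes back to Ginzburg, Rallis and Soudry \cite{GRS1}, and the criterion of Theorem \ref{thm:fourier} for $n=1$ belongs to their theory \cite{GRS2}. The closest works are those of Ginzburg, Jiang and Soudry \cite{GJS}, who composed a residue with a descent to pass between $G_1$ and $G_2$, and of B. Liu \cite{Liu}, who extended this to larger $n$ under additional hypotheses. We take from them the definition of the basic step and the plan of Theorem \ref{thm:corr}. We add three things. A local lemma, valid over all local fields of characteristic zero, makes the correspondence unconditional. The correspondence is then shown to be local and to preserve multiplicity one. Finally, a wave front set argument at a real place shows that arbitrarily many steps can be taken without leaving the space of cusp forms.

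\begin{remark}
For $m>1$ we do not claim that the lifts exhaust $\cA_n(\tau)$. At a real place of discrete type we identify the lifts of generic $\sigma_v$ with cohomologically induced modules when $n$ is even (Proposition \ref{prop:real}). We do not prove the analogous identification for odd $n$ and $m>1$.
\end{remark}

\section*{Notation}

Quadratic spaces are nondegenerate, $\la a\ra$ is the line with form $ax^2$, and $\HH\simeq\la-a\ra\oplus\la a\ra$ is the hyperbolic plane. In subscripts we write $a$ for $\la a\ra$. Put $[H]=H(F)\backslash H(\A)$. Unipotent groups are lifted to the double cover in the canonical way. In inducing to a metaplectic group, each general linear factor is twisted by the genuine character $\gamma$ which occurs in the Weil representation of $\la1\ra$. Archimedean representations are Casselman-Wallach representations, and automorphic forms are smooth. The order $\ord$ of a meromorphic family of operators is negative at a pole.

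Besides \eqref{eq:mult} we use two facts about an irreducible summand of the discrete spectrum of a symplectic or metaplectic group.
\begin{itemize}
\item[(A1)] Almost all of its Satake parameters are those of a sum $\boxplus_i\rho_i\boxtimes\nu_{b_i}$, where the $\rho_i$ are self-dual cuspidal representations of general linear groups and the pairs $(\rho_i,b_i)$ are distinct (\cite[Theorem 1.5.2]{Ar}, \cite[Theorem 1.1]{GI}).
\item[(A2)] Its local components lie in the local packets of this parameter. In particular the parameter determines its infinitesimal character (\cite{Ar}, \cite{Li}).
\end{itemize}
These results rest on the endoscopic classification, whose remaining inputs are supplied in \cite{AGIKMS,HD,Is}.

By (A2) and Harish-Chandra's finiteness theorem $\cA_n(\tau)$ is admissible and semisimple. Submodules are understood to be closed. By admissibility, an element of $\cA_n(\tau)$ which is a locally uniform limit of elements of a submodule belongs to that submodule. Put $\cA_0(\tau)=\C$. Let $\Irr_n(\tau)$ be the set of irreducible submodules of $\cA_n(\tau)$, with one exception: $\Irr_0(\tau)$ is empty if $L(\frac12,\tau)=0$. The elements of $\Irr_n(\tau)$ are spaces of functions, so two of them may a priori be isomorphic.

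\part{The lifting}

\section{Fourier-Jacobi coefficients}\label{sec:2}

Let $E$ be the symplectic space with basis $e_1,\dots,e_{2m}$ and $\la e_i,e_j\ra=c(-1)^i\delta_{i+j,2m+1}$. Given $S$ of dimension $r\leq n$, we identify
\[W_n=(E\otimes S)\oplus W_{n-r}\]
and put $S_i=e_i\otimes S$. Let $f_S\in\fr g=\fr{sp}(W_n)$ send $e_i\otimes s$ to $e_{i+1}\otimes s$ and kill $S_{2m}$ and $W_{n-r}$. Give $S_i$ the degree $m+\frac12-i$ and $W_{n-r}$ the degree $0$. This grades $\fr g$, and $f_S$ has degree $-1$. For $f\in\fr g$ put $\psi_f(\exp X)=\psi(\tr fX)$.

The group $N_S=\exp\fr g_{>0}$ is the radical of a parabolic subgroup with Levi factor $\GL_r^m\times G_{n-r}$. It maps onto the Heisenberg group of $\fr g_{1/2}=S_m\otimes W_{n-r}$. So $N_S\rtimes G_{n-r}$ has a Weil representation $\omega_S$ in which $\exp\fr g_{\geq1}$ acts by $\psi_{f_S}$. We choose the constant $c$ so that the restriction of $\omega_S$ to $G_{n-r}$ is the usual Weil representation of $S$ and $\psi$. With $\theta(\cdot,\phi)$ the theta function of $\phi\in\omega_S$, define
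\[\FJ_S(\varphi,\phi)(g)=\int_{[N_S]}\varphi(ug)\overline{\theta(ug,\phi)}\,du\qquad(g\in G_{n-r}(\A)).\]
If $\dim B=n$, a representation of $G_n(F_v)$ is called \emph{$B$-generic} if it has a nonzero continuous $(N_B,\psi_{f_B})$-equivariant functional.

We recall the exchange of roots (cf. \cite[\S7.1]{GRS2}).

\begin{lemma}\label{lem:exch}
Let $\fr d=\fr c\oplus\fr x\oplus\fr y$ be the Lie algebra of a unipotent group, with $[\fr d,\fr d]\subset\fr c$. Let $\ell$ be a linear form which kills $\fr x$, $\fr y$, $[\fr d,\fr c]$, $[\fr x,\fr x]$ and $[\fr y,\fr y]$, and such that $\ell([x,y])$ is a perfect pairing of $\fr x$ with $\fr y$.
\begin{enumerate}
\item Write $\cF_{\fr n}$ for the Fourier coefficient along $\exp\fr n$ with character $\psi\circ\ell$. Then
\[\cF_{\fr c+\fr y}(\varphi)=\int_{\fr y(\A)}\cF_{\fr c+\fr x}(\exp(y)\varphi)\,dy,\]
and the same holds with $\fr x$ and $\fr y$ interchanged.
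\item Let $\lambda$ be a continuous, possibly vector valued, $(\fr c+\fr x,\psi_v\circ\ell)$-equivariant map on a smooth local representation of moderate growth. Then $y\mapsto\lambda(\exp(y)\xi)$ is a Schwartz function on $\fr y(F_v)$. Its integral $\lambda'(\xi)$ is $(\fr c+\fr y,\psi_v\circ\ell)$-equivariant, and $\lambda'\neq0$ if $\lambda\neq0$. For unramified data $\lambda'(\xi)=\lambda(\xi)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The Fourier expansion along $\fr x$ reads $\cF_{\fr c}(\varphi)=\sum_{y\in\fr y(F)}\cF_{\fr c+\fr x}(\exp(y)\varphi)$. Integrating it over $\fr y(F)\backslash\fr y(\A)$ gives (1). In (2), translating $\xi$ by $\exp x$ multiplies the function by $\psi_v(\ell([y,x]))$. This gives its rapid decay or compact support, and the last assertion. Fourier inversion recovers $\lambda$ from $\lambda'$.
\end{proof}

We apply this to coefficients whose values are functions on a smaller group $G_j(\A)$. By an \emph{elementary transform} we mean either the integral in (1), or the integral of the translates of a coefficient by a vector group against an arbitrary Schwartz function. Two properties will be used.
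\begin{itemize}
\item[(E1)] A coefficient and its transform span spaces with the same closure for locally uniform convergence.
\item[(E2)] The transform of a tensor product of local maps is the tensor product of their local transforms.
\end{itemize}
For (E1) use the inverse formula in the first case, and Schwartz functions tending to a Dirac measure in the second. Property (E2) follows from Lemma \ref{lem:exch}(2).

\begin{lemma}\label{lem:comp}
\begin{enumerate}
\item The composite $\FJ_T\circ\FJ_S$ is obtained from $\FJ_{S\oplus T}$ by finitely many elementary transforms.
\item Work over $F_v$, and let $\dim S+\dim T=n$. Let $\sigma$ be irreducible and $T$-generic. If there is a nonzero continuous $N_S$-invariant intertwining map $\Pi\otimes\bar\omega_S\to\sigma$, then $\Pi$ is $(S\oplus T)$-generic.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $X=\bigoplus_{i\leq m}(S_i\oplus T_i)$ and $f=f_{S\oplus T}$. Let $N_X\subset N_{S\oplus T}$ be the radical of the stabilizer of $X$. For $0\leq d\leq m-1$ give $S_i$ the position $i$ and $T_i$ the position $i+d$. Let $\fr a_d\subset\fr{gl}(X)$ be the sum of the blocks which strictly lower the position and whose target is not $S_m$. The group $A_d=\exp\fr a_d$ acts trivially on the quotient $S_m\oplus T_m$ of $X$. So we can define
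\[\cF_d(\varphi,\Phi)(g)=\int_{[A_d]}\int_{[N_X]}\varphi(uzg)\overline{\psi_f(z)\theta(ug,\Phi)}\,du\,dz\qquad(\Phi\in\omega_{S\oplus T}).\]
Then $\cF_0=\FJ_{S\oplus T}$. In passing from $\fr a_d$ to $\fr a_{d+1}$ we lose the blocks $x_i\in\Hom(S_{i+d+1},T_i)$ and gain the blocks $y_i\in\Hom(T_i,S_{i+d})$, where $1\leq i\leq m-d-1$. For the intermediate shift $d+\frac12$ these blocks lower the position by $\frac12$, and those of $\fr a_d\cap\fr a_{d+1}$ lower it by at least $1$. The pairing $\tr(f[y,x])$ is a nonzero multiple of $\sum_i\tr(y_ix_i)-\sum_i\tr(x_iy_{i+1})$, which is perfect. Lemma \ref{lem:exch} therefore leads from $\cF_d$ to $\cF_{d+1}$.

Now $N_SN_T=N_XA_{m-1}Y$, where $Y=\Hom(T_1\oplus\cdots\oplus T_m,S_m)$. Use the mixed model of $\omega_S$, in which $\phi$ is a Schwartz function on $Y(\A)$ with values in the Weil representation of $S$ for the smallest of the three symplectic spaces. The theta function of $\phi$ is a sum over $Y(F)$, and unfolding this sum gives
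\[\FJ_T(\FJ_S(\varphi,\phi),\phi')=\int_{Y(\A)}\cF_{m-1}(y\varphi,\phi(y)\otimes\phi')\,dy.\]
This proves (1).

In (2) the map has dense image, so its composite with the functional on $\sigma$ is nonzero. The restriction of $\omega_S\otimes\psi_{f_T}$ to $N_SN_T$ is Schwartz induced from the character $\psi_f$ of $N_XA_{m-1}$. Frobenius reciprocity gives a nonzero $(N_XA_{m-1},\psi_f)$-equivariant functional on $\Pi$. Lemma \ref{lem:exch}(2) carries it to one for $N_XA_0=N_{S\oplus T}$.
\end{proof}

\section{Degenerate principal series and constant terms}\label{sec:3}

For almost all $v$ we have $\tau_v=\mu_1\times\mu_1^{-1}\times\cdots\times\mu_m\times\mu_m^{-1}$ with unramified characters $\mu_i$. Let $I_n(\tau_v)$ be the representation of $G_n(F_v)$ induced from the character $\boxtimes_i\,\mu_i\circ\det$ of the Levi subgroup $\GL_n^m$. Almost all components of a member of $\Irr_n(\tau)$ are subquotients of $I_n(\tau_v)$. For $n\geq2$ let $P$ be the parabolic subgroup of $G_n$ with Levi factor $\GL_{2m}\times G_{n-2}$.

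\begin{lemma}\label{lem:dps}
Work over $F_v$, with $v$ as above.
\begin{enumerate}
\item Let $\exp\fr n$ be a unipotent subgroup with a character $\psi_v\circ\ell$. If a subquotient of $I_n(\tau_v)$ has a nonzero functional equivariant for it, then $\ell$ is the restriction of $\tr(X\,\cdot)$ for some $X\in\fr g$ with $X^{2m}=0$.
\item The Jacquet module of $I_n(\tau_v)$ along $P$ has a filtration in which one piece is $\tau_v[-\frac{n-1}2]\boxtimes I_{n-2}(\tau_v)$ and no other piece has a subquotient generic for $\GL_{2m}$.
\item The $N_a$-coinvariants of $I_n(\tau_v)\otimes\bar\omega_a$ are $I_{n-1}(\tau_v\otimes\chi_{n,a})$.
\end{enumerate}
\end{lemma}

\begin{proof}
The inducing parabolic subgroup is the stabilizer of a self-dual flag with $2m$ steps.

(1) By exactness $I_n(\tau_v)$ itself has such a functional. By the localization principle \cite[\S6]{BZ}, $\ell$ vanishes on $\fr n\cap\fr q$ for the stabilizer $\fr q$ of some flag of this type. Extend $\ell$ to a linear form on $\fr g$ which kills $\fr q$. The corresponding $X$ lies in the nilradical of $\fr q$, so $X^{2m}=0$.

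(2) In the pieces of the geometric lemma, the representation of $\GL_{2m}$ is induced from a character of $\prod_{i\leq m}\GL_{a_i}\times\GL_{b_i}$ with $\sum(a_i+b_i)=2m$. It has a generic subquotient only if all $a_i,b_i\leq1$. Then all of them are $1$, which gives the stated piece.

(3) This is a case of the computations in \cite[Chapter 6]{GRS2} and \cite{Liu}, and we recall the argument. The orbits of $N_a\rtimes G_{n-1}$ are represented by flags adapted to the $e_i$ and to $W_{n-1}$. Let $b(i)$ be the step in which $e_i$ first appears. If $b(i)\leq b(i+1)$, then the root group which adds multiples of $e_i$ to $e_{i+1}$ fixes the flag. It acts on $\omega_a$ by a nontrivial character, so the orbit contributes nothing. Only the orbit with $b(i)=2m+1-i$ remains.

Its stabilizer in $N_a$ maps onto a Lagrangian subgroup of the Heisenberg group. The coinvariants of $\omega_a$ under this subgroup form a line, on which the Siegel parabolic subgroup acts by $\gamma\chi_a|\det|^{1/2}$. So the result is induced from a character of $\GL_{n-1}^m$, with the stated quadratic twist. Put $\rho_{n,i}=(m-i+1)n-\frac{n-1}2$. Apart from $\mu_i$, the $i$th exponent of this character is
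\[\rho_{n,i}+\tfrac12+(i-1-m)=\rho_{n-1,i}.\]
The three terms come from the normalization of $I_n$, from $\omega_a$, and from the measure on the orbit of $N_a$.
\end{proof}

\begin{lemma}\label{lem:auto}
Let $\varphi$ be a smooth function of uniform moderate growth on $[G_n]$. Assume that, for almost all $v$, it generates under $G_n(F_v)$ a subquotient of a finite sum of copies of $I_n(\tau_v)$. Then $\varphi\in\cA_n(\tau)$. Its cuspidal components involve no polynomial factors, and lie in representations induced from
\begin{equation}\label{eq:comp}
\tau[1-\tfrac{n+1}2]\boxtimes\tau[2-\tfrac{n+1}2]\boxtimes\cdots\boxtimes\tau[j-\tfrac{n+1}2]\boxtimes\sigma_0,
\end{equation}
where $0\leq j\leq\frac n2$ and $\sigma_0\subset\cA_{n-2j}(\tau)$ is cuspidal.
\end{lemma}

\begin{proof}
Let $Q$ be a standard parabolic subgroup with Levi factor $M$, and write $M(\A)=A_MM(\A)^1$ with $A_M\simeq\R^j$. Pair the constant term $\varphi_Q$ over $M(F)\backslash M(\A)^1$ with a form in an irreducible cuspidal representation. This gives a function on $A_M$. The Jacquet modules at almost all $v$ have finite length, so $\varphi_Q$ is finite under the center of $M(F_v)$. Our function is therefore finite under translation by a lattice commensurable with $(\log q_v)\Z^j$. Two places of different residue characteristics give a dense group of translations. Hence the function is an exponential polynomial.

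Each of its exponents gives a cuspidal representation of $M(\A)$, not necessarily unitary, almost all of whose components occur in the Jacquet module of $I_n(\tau_v)$. By (A1) for the classical factor of $M$ and the classification theorem of \cite{JS}, its general linear factors are twists $\tau[z]$. Repeated use of Lemma \ref{lem:dps}(2) shows that it has the form \eqref{eq:comp}. It also shows that the centers of the general linear factors of $M(F_v)$ act by a character on the Whittaker coinvariants of the Jacquet module for these factors. This excludes polynomial factors.

By (A2) all representations induced from \eqref{eq:comp} have the same infinitesimal character. A function of moderate growth with no cuspidal components is zero \cite[I.3.4]{MW3}. So $\varphi$ has that infinitesimal character and is an automorphic form. The exponents in \eqref{eq:comp} are negative, so $\varphi$ is square integrable \cite[I.4.11]{MW3}.
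\end{proof}

Lemmas \ref{lem:comp}, \ref{lem:dps}(3) and \ref{lem:auto} show that $\FJ_S$ maps $\cA_n(\tau)$ to $\cA_{n-r}(\tau\otimes\chi_{n,S})$. For a submodule $\cV$ we write $\FJ_S\cV$ for the submodule generated by its coefficients. By (E1),
\begin{equation}\label{eq:ST}
\FJ_T\FJ_S\cV=\FJ_{S\oplus T}\cV.
\end{equation}
Lemma \ref{lem:auto} also shows that $\cA_1(\tau)$ consists of cusp forms. For $n\geq2$ it shows that the constant terms of $\cA_n(\tau)$ along $P$ lie in $\tau[-\frac{n-1}2]\rtimes\cA_{n-2}(\tau)$. Let $C\cV$ be the smallest submodule of $\cA_{n-2}(\tau)$ such that those of $\cV$ lie in $\tau[-\frac{n-1}2]\rtimes C\cV$. Then $\cV$ is cuspidal if and only if $C\cV=0$.

Let $\mathcal W(\varphi)$ be the function on $G_{n-2}(\A)$ obtained from $\varphi_P$ by taking a Whittaker coefficient on $\GL_{2m}$. Since $\tau$ is generic, the functions $\mathcal W(\varphi)$ with $\varphi\in\cV$ generate $C\cV$. Identities like the next one occur in \cite{GRS2,GJS,Liu}. Our proof deforms the grading, in the manner of \cite{GGS}.

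\begin{proposition}\label{prop:hyp}
On $\cA_n(\tau)$ with $n\geq2$, the composite $\FJ_a\circ\FJ_{-a}$ is obtained from $\mathcal W$ by finitely many elementary transforms, which depend only on $m$, $n$ and $a$. In particular $\FJ_a\FJ_{-a}\cV=C\cV$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:comp} it suffices to treat $\FJ_\HH$. Put $f=f_\HH$, and let $h_+,h_-$ be an isotropic basis of $\HH$. Let $Z\in\fr g$ act by $\pm1$ on $E\otimes h_\pm$ and by $0$ on $W_{n-2}$. For $t>0$ add $tZ$ to the grading. The element $f$ still has degree $-1$. Let $\cF^t$ be the Fourier coefficient along $\exp\fr g_{>1/2}$ with character $\psi_f$, for the new grading.

For large $t$ we have $\cF^t=\mathcal W$. For small $t$ the group of $\cF^t$ is the inverse image in $N_\HH$ of the Lagrangian subspace $h_+\otimes W_{n-2}$. Unfolding the theta series then shows that $\FJ_\HH$ is an elementary transform of $\cF^t$.

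The coefficient $\cF^t$ changes at finitely many values of $t$. Fix one of them and use its grading. Write $\fr g_{1/2}=\fr a^+\oplus\fr a^-$ according to the sign of the $Z$-weight; the weight zero does not occur. Just above $t$ the Lie algebra of integration is $\fr g_{>1/2}+\fr a^+$, and just below $t$ it is $\fr g_{>1/2}+\fr a^-$. Both $\fr a^\pm$ are isotropic for the form $\tr(f[x,y])$ on $\fr g_{1/2}$. The radical $\fr r$ of this form is the centralizer of $f$ in $\fr g_{1/2}$. Elements commuting with $f$ have nonpositive degree in the original grading, so $\fr r\subset\fr a^+$.

We claim that the coefficient along $\exp\fr g_{>1/2}$ is already invariant under $\exp\fr r(\A)$. Expand it along $\fr r$. Let $\ell$ be the linear form on $\fr c=\fr g_{>1/2}+\fr r$ belonging to a nonzero term. Lemma \ref{lem:dps}(1) represents $\ell$ by some $X\in\fr g(F_v)$ with $X^{2m}=0$. Necessarily $X=f+X'+X''$, where $X'$ has degree $-\frac12$ and $X''$ has degrees greater than $-\frac12$. The component of $X^{2m}$ of degree $\frac12-2m$ gives
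\begin{equation}\label{eq:higman}
\sum_{i+j=2m-1}f^iX'f^j=0.
\end{equation}
Let $b_0$ send $e_{2m}\otimes h$ to $e_1\otimes h$ and kill the other $e_i\otimes\HH$ and $W_{n-2}$. The projection $p$ onto $E\otimes\HH$ equals $\sum_{i+j=2m-1}f^jb_0f^i$. An element $x\in\fr r$ commutes with $f$ and satisfies $x=xp+px(1-p)$. Hence $x=\sum f^jbf^i$ with $b=xb_0+b_0x(1-p)$. Now \eqref{eq:higman} gives $\ell(x)=\tr(X'x)=0$, which proves the claim.

Apply Lemma \ref{lem:exch} with this $\fr c$, with $\fr y=\fr a^-$, and with $\fr x$ a complement of $\fr r$ in $\fr a^+$. It expresses the coefficient below $t$ as an elementary transform of the coefficient above $t$.
\end{proof}

\section{Intertwining operators and residues}\label{sec:4}

In this section $n\geq0$ and $x=\frac{n+1}2$. For a local or global representation $\sigma$ let
\[M(s,\sigma):\tau[s]\rtimes\sigma\to\tau[-s]\rtimes\sigma\]
be the unnormalized intertwining operator. A local operator has order at most $0$ at every point, as one sees from sections supported in the open cell.

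The proof of the next lemma adapts an argument for products of simple modules due to Kang, Kashiwara, Kim and Oh \cite{KKKO} (see also \cite{LMi}). For $p$-adic classical groups and $\sigma$ of Arthur type the image of the operator was studied by M\oe glin \cite{Mo}.

\begin{lemma}\label{lem:socle}
Fix a place $v$ and drop it from the notation. Let $\sigma$ be an irreducible representation of $G_n$.
\begin{enumerate}
\item The representation $\tau[-x]\rtimes\sigma$ has a unique irreducible submodule $R\sigma$. It is the image of the leading Laurent coefficient $M^*$ of $M(s,\sigma)$ at $s=x$.
\item $\ord_{s=x}M(s,R\sigma)=\ord_{s=x}M(s,\sigma)+\ord_{s=0}L(s,\tau\times\tau)$.
\item If $R\sigma\simeq R\sigma'$, then $\sigma\simeq\sigma'$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may work with vectors finite under a maximal compact subgroup $K$. Write $A(z,z'):\tau[z]\times\tau[z']\to\tau[z']\times\tau[z]$ for the standard operator. As $\tau$ is unitary and generic, its Langlands exponents have absolute value less than $\frac12$. So the integral $A(x,-x)$ converges absolutely. The operator $L(z-z',\tau\times\tau)^{-1}A(z,z')$ is holomorphic and nonzero at $z=z'$ \cite[I.10]{MW2}. It is a scalar there because $\tau\times\tau$ is irreducible.

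Let $\Sigma$ be an irreducible submodule of $\tau[-x]\rtimes\sigma$, and let $q:\tau[x]\rtimes\sigma\to\Sigma'$ be any nonzero intertwining map. We claim that the composite
\begin{multline*}
T_q:\tau[x]\rtimes\Sigma\subset\tau[x]\times\tau[-x]\rtimes\sigma\\
\xrightarrow{A(x,-x)}\tau[-x]\times\tau[x]\rtimes\sigma\xrightarrow{\ q\ }\tau[-x]\rtimes\Sigma'
\end{multline*}
is nonzero. Evaluation at the identity gives a map $\lambda$ from $\Sigma$ to $\tau[-x]\boxtimes\sigma$. Likewise the transpose of $q$ gives a map $\lambda'$ from the contragredient of $\Sigma'$ to that of $\tau[x]\boxtimes\sigma$. Both maps are surjective, since their targets are irreducible. For $\Phi$ in the source of $T_q$ and $\Phi'$ in the contragredient of its target we have the absolutely convergent integral
\begin{equation}\label{eq:kernel}
\la T_q\Phi,\Phi'\ra=\int_{\mathcal Y}\la\lambda\Phi(wg),\lambda'\Phi'(g)\ra\,dg.
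\end{equation}
Here $w$ exchanges the two factors $\GL_{2m}$, and $\mathcal Y$ is the homogeneous space of pairs $(X_1,X_2)$ of independent, mutually orthogonal, isotropic subspaces of dimension $2m$. We may multiply $\Phi$ by any $K$-finite function of one of these subspaces and $\Phi'$ by any $K$-finite function of the other. Such products separate the points of $\mathcal Y$. By the Stone-Weierstrass theorem, $T_q$ determines the continuous integrand of \eqref{eq:kernel}. At the base point this integrand is a nondegenerate pairing composed with $\lambda$ and $\lambda'$. So $T_q\neq0$, and moreover $T_q$ determines $\ker\lambda$.

The operator $M(s,\Sigma)$ is the restriction of $A(-x,-s)M(s,\sigma)A(s,-x)$. Since $T_{M^*}\neq0$, its leading coefficient at $x$ is a nonzero multiple of $T_{M^*}$, and its order is as in (2). In particular $T_{M^*}$ takes values in $\tau[-x]\rtimes\Sigma$. Thus $T_q=0$ when $q$ is $M^*$ followed by the quotient map by $\Sigma$. By the claim this $q$ is zero, so the image of $M^*$ is $\Sigma$. This proves (1) and (2).

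Finally, regard $M^*$ as a map onto $\Sigma$. The leading coefficient of $M(s,\Sigma)$ depends only on $\Sigma$, and it determines $\Sigma/\ker\lambda\simeq\tau[-x]\boxtimes\sigma$. This proves (3).
\end{proof}

We return to the number field. For $\sigma\subset\cA_n(\tau)$ let $\mathbf E(s,\Phi)$ be the Eisenstein series on $G_{n+2}$ attached to a section $\Phi$ of $\tau[s]\rtimes\sigma$.

\begin{proposition}\label{prop:res}
\begin{enumerate}
\item For $\sigma\in\Irr_n(\tau)$ the series $\mathbf E(s,\cdot)$ has a simple pole at $s=x$. Its residues form a member $R\sigma\simeq\otimes'_vR\sigma_v$ of $\Irr_{n+2}(\tau)$, and $CR\sigma=\sigma$.
\item Assume that $n\geq1$ or $L(\frac12,\tau)\neq0$. If every component of $\Sigma\in\Irr_{n+2}(\tau)$ has the form $R\sigma_v$, then $\Sigma$ is not cuspidal.
\item Every noncuspidal $\Sigma\in\Irr_{n+2}(\tau)$ equals $R\sigma$ for some $\sigma\in\Irr_n(\tau)$.
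\end{enumerate}
\end{proposition}

\begin{proof}
Outside a large finite set $\fr S$ of places, the local operators together act on the spherical vector by
\[r_n(s)=\frac{L^{\fr S}(s-\frac{n-1}2,\tau\times\tau)}{L^{\fr S}(s+\frac{n+1}2,\tau\times\tau)}\,c_n(s),\]
where $c_n(s)$ is
\[\frac{L^{\fr S}(2s,\tau,\Sym^2)}{L^{\fr S}(2s+1,\tau,\Sym^2)}\quad\text{or}\quad\frac{L^{\fr S}(s,\tau)L^{\fr S}(2s,\tau,\wedge^2)}{L^{\fr S}(s+1,\tau)L^{\fr S}(2s+1,\tau,\wedge^2)}\]
according as $n$ is odd or even. If $n\geq1$, the Euler products in $c_n$ converge absolutely at $s=x$. If $n=0$, then $c_0$ has a pole at $\frac12$ exactly when $L(\frac12,\tau)\neq0$.

(1) The function $r_n(s)$ has a pole at $x$, and so has $M(s,\sigma)$. In the constant term of $\mathbf E(s,\Phi)$ along $P$, the terms other than $M(s,\sigma)\Phi$ have exponents $s$ and $1-x$. They cannot cancel this pole.

The cuspidal components of $\mathbf E(s,\Phi)$ arise by inserting $\tau[s]$ or $\tau[-s]$ into \eqref{eq:comp} \cite[II.1.7]{MW3}. Those with $\tau[s]$ involve only the operators exchanging $\tau[s]$ with $\tau[z]$, where $z\leq-\frac12$ and $x\geq\frac32$. These are holomorphic at $s=x$, because $x-z>1$ \cite{MW2}. Hence all polar coefficients have only negative exponents, and they lie in $\cA_{n+2}(\tau)$. The Casimir operator is a scalar on that space, while its eigenvalue on $\mathbf E(s,\Phi)$ has nonzero derivative at $x$. So the pole is simple. A residue is orthogonal to cusp forms, hence is determined by its constant term $\mathrm{Res}\,M(s,\sigma)\Phi$. Now apply Lemma \ref{lem:socle}(1).

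(2) By Lemma \ref{lem:socle}(2) and the formula for $r_{n+2}$, the order of $M(s,\Sigma)$ at $x$ is at most that of $L(s-x,\tau\times\tau)c_n(s)$, where the $L$-function is complete. So $M(s,\Sigma)$ has a pole at $x$. If $\Sigma$ were cuspidal, the Eisenstein series of $\tau[s]\rtimes\Sigma$ would have a nonzero square integrable residue at $x$ \cite[IV.3.11]{MW3}. In the cuspidal support of its parameter, $\tau[x]$ would occur twice and no higher twist of $\tau$ would occur. The parameter would then contain $\tau\boxtimes\nu_{n+2}$ twice, contrary to (A1).

(3) If $n=0$, the existence of $\Sigma$ forces $M(s,1)$ to have a pole at $\frac12$, by Langlands' description of the residual spectrum. The local integrals converge there, so $L(\frac12,\tau)\neq0$.

In general, $\Sigma$ embeds in $\tau[-x]\rtimes\sigma$ for each irreducible summand $\sigma$ of $C\Sigma$. By Lemma \ref{lem:socle} these summands are isomorphic and the embeddings are proportional. The minimality of $C\Sigma$ shows that $\sigma=C\Sigma$ is irreducible. The spaces $\Sigma$ and $R\sigma$ have the same constant terms along $P$. Subtracting from each form in $\Sigma$ the form in $R\sigma$ with the same constant term, we get an intertwining map from $\Sigma$ to the cusp forms. It is zero by (2).
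\end{proof}

\section{The correspondence and the multiplicity formula}\label{sec:5}

For $\sigma\in\Irr_n(\tau)$ and $a\in F^\times$ define
\[\Ik_a\sigma=\FJ_{-a}R\sigma\subset\cA_{n+1}(\tau'),\qquad\tau'=\tau\otimes\chi_{n+1,a}.\]
Propositions \ref{prop:hyp} and \ref{prop:res} give
\begin{equation}\label{eq:section}
\FJ_a\Ik_a\sigma=\sigma.
\end{equation}
The next lemma is the part of the Rankin-Selberg unfolding of \cite{GJRS} that we need. We prove it because $\sigma$ is not assumed to be cuspidal.

\begin{lemma}\label{lem:unfold}
If $\Pi\in\Irr_{n+1}(\tau')$ is cuspidal and $\FJ_a\Pi=0$, then $\Pi$ is orthogonal to $\Ik_a\sigma$.
\end{lemma}

\begin{proof}
Put $H=N_{-a}\rtimes G_{n+1}\subset G_{n+2}$. Let $\varphi\in\Pi$, viewed as a function on $[H]$, and let $\theta$ be a theta function of $\omega_{-a}$. It is enough to show that $\int_{[H]}\mathbf E(s,\Phi)\overline{\varphi\theta}=0$ for $\mathrm{Re}\,s$ large.

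Unfold the series. We get a sum over the $H(F)$-orbits of isotropic subspaces $Y\subset W_{n+2}$ of dimension $2m$. The section is invariant under the radical $N_Y$ of the stabilizer of $Y$. So the orbit of $Y$ contributes zero if all right translates of $\varphi\theta$ have integral zero over $[L]$ for some subgroup $L$ of $H\cap N_Y$. (Such an $L$ is subnormal, so we can integrate over it first.)

We may take $Y$ to be spanned by some of the $e_i$ and by a subspace $Y_0\subset W_{n+1}$. Put $t(i)=1$ if $e_i\in Y$, $t(i)=-1$ if $e_{2m+1-i}\in Y$, and $t(i)=0$ otherwise. If $t(i)>t(i+1)$ for some $i$, take for $L$ the root group which adds multiples of $e_i$ to $e_{i+1}$. It fixes $\varphi$ and acts on $\theta$ by a nontrivial character. We may therefore assume that $t(1)\leq\cdots\leq t(m)\leq0$. Let $N_0\subset G_{n+1}$ be the radical of the stabilizer of $Y_0$, and let $\theta=\sum_{\xi\in Y_0^*(F)}\theta^\xi$ be the Fourier expansion along $e_m\otimes Y_0$. The term $\theta^0$ is left $N_0(\A)$-invariant, so $\varphi\theta^0$ has integral zero over $[N_0]$. If $t(m)=0$, we can take $L=N_0\cdot(e_m\otimes Y_0)$.

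In the remaining case $t(1)=\cdots=t(m)=-1$ and $\dim Y_0=m$. Take $L=N_0$. For $\xi\neq0$ and $h\in H(\A)$ consider
\[p\mapsto\int_{[N_0]}(\varphi\theta^\xi)(uph)\,du,\]
a function on the mirabolic subgroup of $\GL(Y_0)$ which fixes $\xi$. The function $\theta^\xi$ is invariant under the radical of the stabilizer of any subspace of $\ker\xi$. As $\varphi$ is cuspidal, our function is cuspidal on the mirabolic subgroup. On the Heisenberg quotient of $N_0$ defined by $\xi$, the function $\theta^\xi$ is a theta function of $\omega_{-a}=\bar\omega_a$. So the Whittaker coefficients of our function are values of coefficients $\FJ_a$ of $\Pi$, and they vanish. By its Whittaker expansion the function is zero.
\end{proof}

\begin{theorem}\label{thm:corr}
For every $n\geq0$ the map $\Ik_a$ is a bijection from $\Irr_n(\tau)$ onto the set of $\Pi\in\Irr_{n+1}(\tau')$ with $\FJ_a\Pi\neq0$. Its inverse is $\FJ_a$. Moreover $\Ik_{-a}\Ik_a\sigma=R\sigma$.
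\end{theorem}

\begin{proof}
Let $\Pi$ be an irreducible submodule of $\Ik_a\sigma$. Then $\FJ_a\Pi\neq0$. This follows from Lemma \ref{lem:unfold} if $\Pi$ is cuspidal, and from $\FJ_{-a}\FJ_a\Pi=C\Pi$ if it is not. Hence $\FJ_a\Pi=\sigma$ by \eqref{eq:section}.

Now let $\Pi\in\Irr_{n+1}(\tau')$ be any member with $\FJ_a\Pi\neq0$. Take an irreducible submodule $\Sigma$ of $\Ik_{-a}\Pi\subset\cA_{n+2}(\tau)$. The first paragraph, applied one step higher, gives $\FJ_{-a}\Sigma=\Pi$. Thus $C\Sigma=\FJ_a\Pi\neq0$. By Proposition \ref{prop:res} the space $\sigma'=\FJ_a\Pi$ belongs to $\Irr_n(\tau)$, and $\Sigma=R\sigma'$. Therefore
\[\Pi=\FJ_{-a}R\sigma'=\Ik_a\sigma',\qquad\Ik_{-a}\Pi=R\sigma'.\]
For $\Pi\subset\Ik_a\sigma$ we have $\sigma'=\sigma$, so $\Ik_a\sigma=\Pi$ is irreducible. All the assertions follow.
\end{proof}

For $S=\la a_1\ra\oplus\cdots\oplus\la a_r\ra$ put $\Ik_S=\Ik_{a_r}\circ\cdots\circ\Ik_{a_1}$. By \eqref{eq:ST} it is inverse to $\FJ_S$, so it does not depend on the diagonalization.

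Fix local data $(F_v,\psi_v,\tau_v)$ and $n\geq1$. Let $\cX_n(\tau_v)$ be the set of representations of $G_n(F_v)$ which are components of a member of $\Irr_n(\dot\tau)$, for some global data $(\dot F,\dot\psi,\dot\tau)$ and some place at which these localize to the given data.

\begin{proposition}\label{prop:local}
There are injective maps $\Ik_{S_v}:\cX_n(\tau_v)\to\cX_{n+r}(\tau_v\otimes\chi_{n+r,S_v})$, depending only on the isometry class of the $r$-dimensional space $S_v$, such that $(\Ik_S\sigma)_v\simeq\Ik_{S_v}\sigma_v$ in every global situation. They satisfy $\Ik_{S_v\oplus T_v}=\Ik_{S_v}\Ik_{T_v}$ and $\Ik_\HH=R$. For unramified data they preserve unramified representations. Moreover $\cX_1(\tau_v)=\Mp(\tau_v)$.
\end{proposition}

\begin{proof}
Let $\sigma\in\Irr_n(\tau)$ and $\Pi=\Ik_a\sigma$. The map $\mathcal W:R\sigma\to\sigma$ is the tensor product of the local maps $R\sigma_v\subset\tau_v[-x]\rtimes\sigma_v\to\sigma_v$ given by evaluation at $1$ and the Whittaker functional of $\tau_v$. By Proposition \ref{prop:hyp} and (E2), the composite $\FJ_a\circ\FJ_{-a}$ on $R\sigma$ is the tensor product of maps
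\[\lambda_v:\cV_v\otimes\bar\omega_{a,v}\to\sigma_v,\qquad\cV_v=R\sigma_v\otimes\bar\omega_{-a,v}.\]
The tensor products are completed at archimedean places. Up to a scalar and conjugation, $\lambda_v$ depends only on $F_v$, $\psi_v$, $\tau_v$, $\sigma_v$ and the square class of $a$ in $F_v$.

Fix a pure tensor $\xi^v\in\otimes'_{w\neq v}\cV_w$ on which $\otimes_{w\neq v}\lambda_w$ is not identically zero. Consider the $G_{n+1}(F_v)$-map $\cV_v\to\Pi$ given by $\xi\mapsto\FJ_{-a}(\xi\otimes\xi^v)$. Since $\Pi$ is irreducible and $\FJ_a\Pi\neq0$, a form in $\Pi$ is zero if $\FJ_a$ kills all of its translates. So the kernel of our map is
\[\mathcal K_v=\{\xi\mid\lambda_v(g\xi\otimes\phi)=0\text{ for all }g\in G_{n+1}(F_v)\text{ and all }\phi\}.\]
The module of $K$-finite vectors in $\cV_v/\mathcal K_v$ is thus a nonzero $\Pi_v$-isotypic module, and it is defined in purely local terms. This determines $\Pi_v$. For unramified data $\lambda_v$ is nonzero on the spherical vectors by Lemma \ref{lem:exch}(2), so $\Pi_v$ is unramified.

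By weak approximation, a global quadratic space has a diagonalization whose square classes at $v$ are those of any given local diagonalization. This defines $\Ik_{S_v}$, and the two identities follow from their global versions. Injectivity follows from $\Ik_{-a}\Ik_a=R$ and Lemma \ref{lem:socle}(3).

It remains to globalize a given $\sigma_v\in\Mp(\tau_v)$. Choose a quadratic extension $\dot F/F$ such that the base change $\dot\tau$ is cuspidal, and which splits at $v$, at the archimedean places and at the places where $\tau$ ramifies. The local root numbers of $\dot\tau$ are signs, and the nontrivial ones occur in pairs. So $\varepsilon(\frac12,\dot\tau)=1$. Put $\sigma_v$ at both places over $v$ and the member with trivial label elsewhere. The result is automorphic by \eqref{eq:mult}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $S_v$ is split of dimension $2k$, then $\Ik_{S_v}\sigma_v=R^k\sigma_v$. This is a quotient of $\tau_v[k]\times\cdots\times\tau_v[1]\rtimes\sigma_v$ by Lemma \ref{lem:socle}(1). The exponents of $\tau_v$ and $\sigma_v$ are less than $\frac12$ in absolute value, so it is the Langlands quotient. Together with Proposition \ref{prop:local} this proves (1).

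For (2) let $j\geq1$, and let $\sigma_v\in\cX_j(\tau_v)$ be given for all $v$, almost all unramified. We claim that $\Ik_a$ is a bijection from the submodules of the discrete spectrum isomorphic to $\otimes'_v\sigma_v$ onto those isomorphic to $\otimes'_v\Ik_a\sigma_v$. Only surjectivity needs proof. Let $\Pi$ be a submodule of the second kind. Its Satake parameters show that $\Pi\in\Irr_{j+1}(\tau\otimes\chi_{j+1,a})$. By Proposition \ref{prop:local},
\[\Ik_{-a}\Pi\simeq\otimes'_vR\sigma_v.\]
So $\Ik_{-a}\Pi$ is not cuspidal, by Proposition \ref{prop:res}(2). This means that $\FJ_a\Pi=C\,\Ik_{-a}\Pi\neq0$. Theorem \ref{thm:corr} gives $\Pi=\Ik_a\sigma'$, and $\sigma'_v\simeq\sigma_v$ by the injectivity of the local maps. This proves the claim.

A representation has multiplicity $0$ or $1$ exactly when the number of submodules isomorphic to it is $0$ or $1$. Hence (2) follows from \eqref{eq:mult} by applying the claim $n-1$ times. Part (3) follows from Theorem \ref{thm:corr} and \eqref{eq:ST}.
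\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fourier}]
By Theorem \ref{thm:corr} and \eqref{eq:ST}, the members $\Pi$ of $\Irr_n(\tau)$ with $\FJ_B\Pi\neq0$ are in bijection with $\Irr_0(\tau\otimes\chi_{n,B})$. This set has one element if the central value is nonzero, and is empty otherwise. If $\Pi$ had a second copy, some diagonal copy would be another irreducible submodule on which $\FJ_B$ is nonzero. The assertion on cuspidality is proved at the end of Section \ref{sec:6}.
\end{proof}

\part{Cuspidality}

\section{Real places}\label{sec:6}

We first work over $\R$. Let $\WF(\Pi)$ be Howe's wave front set \cite{Ho} of a unitary representation $\Pi$ of a symplectic group. We view it in $\fr g$ by means of $\psi$ and the trace form. The following lemma is a real analogue of one half of the theorem of M\oe glin and Waldspurger on degenerate Whittaker models \cite{MW1}.

\begin{lemma}\label{lem:wf}
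Let $\fr g=\bigoplus_{i\in\Z}\fr g_i$ be a grading, $N=\exp\fr g_{>0}$ and $f\in\fr g_{-1}$. If $\Pi$ is irreducible and unitary and has a nonzero continuous $(N,\psi_f)$-equivariant functional $\lambda$ on its smooth vectors, then $f\in\WF(\Pi)$.
\end{lemma}

\begin{proof}
Let $Q$ be the parabolic subgroup with Lie algebra $\fr g_{\leq0}$. Extend $\psi_{tf}$ to the open set $NQ$ by right $Q$-invariance. Suppose that $f\notin\WF(\Pi)$. By \cite[Theorem 1.4]{Ho} there is a neighbourhood of $1$ with the following property. For each $A>0$ there is $k$ such that
\[\|\Pi(\beta\overline{\psi_{tf}})\|\ll t^{-A}\|\beta\|_{C^k}\qquad(t\geq1)\]
for all $\beta$ supported in the neighbourhood. The Dirac measure on $Q$ is a finite sum of derivatives of $C^k$ functions with small support. So if $\alpha\in C_c^\infty(N)$ has small support and integral $1$, then
\begin{equation}\label{eq:decay}
\Bigl\|\int_N\alpha(u)\overline{\psi_{tf}(u)}\Pi(u)\eta\,du\Bigr\|\ll t^{-A}\sum_j\|\Pi(Y_j)\eta\|
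\end{equation}
for all smooth vectors $\eta$, with finitely many $Y_j\in U(\fr g_{\leq0})$ depending on $A$.

Let $a_t$ be the group element acting on $\fr g_i$ by $t^i$. For a smooth vector $\xi$ put
\[\xi_t=\int_N\alpha(u)\overline{\psi_{tf}(u)}\Pi(a_tua_t^{-1})\xi\,du.\]
Then $\lambda(\xi_t)=\lambda(\xi)$. The norms $\|\Pi(Y_j)\Pi(a_t^{-1})\xi\|$ are bounded for $t\geq1$, so \eqref{eq:decay} shows that $\|\xi_t\|$ decays rapidly. Every Sobolev norm of $\xi_t$ grows at most polynomially. The inequality $\|\eta\|_k^2\ll\|\eta\|\,\|\eta\|_{2k}$ now shows that $\xi_t\to0$ in the smooth topology. Hence $\lambda(\xi)=0$, a contradiction.
\end{proof}

If $X\in\fr g$ and $X^{2m}=0$, then $\pm\la X^{2m-1}w,w'\ra$ is a symmetric form on $W_n$. Let $(p(X),q(X))$ be its signature. We fix the sign so that $f_S$ has the signature of $S$. The functions $p$ and $q$ are lower semicontinuous.

\begin{lemma}\label{lem:packet}
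Let $n$ be even and $\tau_v$ of discrete type. The members of the packet of $\tau_v\boxtimes\nu_n\oplus1$ are among certain irreducible modules $A(p_1,\dots,p_m)$ of the form $A_{\fr q}(\lambda)$, where $0\leq p_i\leq n$ and the Levi subgroup of $\fr q$ is isomorphic to $\prod_iU(p_i,n-p_i)$. Every $X\in\WF(A(p_1,\dots,p_m))$ satisfies
\[X^{2m}=0,\qquad p(X)\leq\min_ip_i,\qquad q(X)\leq\min_i(n-p_i).\]
\end{lemma}

\begin{proof}
By M\oe glin and Renard \cite{MR1,MR2}, the packet consists of constituents of modules $A_{\fr q}(\lambda)$ in the weakly fair range. There is one such module for each class of $\theta$-stable parabolic subalgebras $\fr q=\fr l+\fr u$ with $\fr l\simeq\fr{gl}_n^m$.

A weakly fair $A_{\fr q}(\lambda)$ is irreducible or zero if the moment map of the cotangent bundle of the flag variety of $\fr q$ is birational with normal image (\cite{BB}, \cite{Vo}; see also \cite[Chapter VIII]{KV}). Here the image is the closure of the even orbit $[(2m)^n]$, and $\fr q$ is its Jacobson-Morozov parabolic subalgebra. So the map is birational. After removal of common rows, the only minimal degeneration is from the regular to the subregular orbit of $\fr{sp}_{2m}$. So the closure is normal by \cite{KP}.

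Write $W_n\otimes\C=W^+\oplus W^-$ for the decomposition under the maximal compact subgroup, and $\fr g_\C=\fr k\oplus\fr p$. Then $\fr q$ is the stabilizer of a flag with quotients $V_i=V_i^+\oplus V_i^-$ for $1\leq i\leq2m$. Let $p_i$ be $\dim V_i^+$ for odd $i$ and $\dim V_i^-$ for even $i$. By duality $p_{2m+1-i}=p_i$, and $(p_1,\dots,p_m)$ determines the class of $\fr q$. The associated variety of $A_{\fr q}(\lambda)$ lies in $K_\C(\fr u\cap\fr p)$. An element $Y\in\fr u\cap\fr p$ maps $V_{i+1}^\pm$ to $V_i^\mp$. So the two components $W^-\to W^+$ and $W^+\to W^-$ of $Y^{2m-1}$ have ranks at most $\min p_i$ and $\min(n-p_i)$.

By \cite{SV} the wave front set and the associated variety match under the Kostant-Sekiguchi correspondence. This correspondence preserves signed Young diagrams. The two ranks count the rows of length $2m$ of each sign, and so do $p(X)$ and $q(X)$. We obtain the lemma after interchanging $W^+$ and $W^-$ if necessary.
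\end{proof}

For $\tau_v$ of discrete type, $\Mp(\tau_v)$ consists of the genuine limits of discrete series with a given infinitesimal character \cite{AB}. The two large ones are respectively $\la1\ra$-generic and $\la-1\ra$-generic. Note also that $\tau_v\otimes\mathrm{sgn}\simeq\tau_v$.

\begin{proposition}\label{prop:real}
Let $v$ be real, $\tau_v$ of discrete type and $n$ even. Suppose that $\sigma_v\in\Mp(\tau_v)$ is $\la a\ra$-generic and that $S_v\oplus\la a\ra$ has signature $(p,n-p)$. Then $\Ik_{S_v}(\sigma_v)\simeq A(p,\dots,p)$.
\end{proposition}

\begin{proof}
Globalize $\sigma_v$ and $S_v$. The global coefficient $\FJ_S$ gives a nonzero map $\Ik_{S_v}(\sigma_v)\otimes\bar\omega_{S_v}\to\sigma_v$. So $\Ik_{S_v}(\sigma_v)$ is $(S_v\oplus\la a\ra)$-generic by Lemma \ref{lem:comp}(2). By Lemma \ref{lem:wf} its wave front set contains an element of signature $(p,n-p)$. It lies in the packet by (A2), and Lemma \ref{lem:packet} forces all $p_i$ to equal $p$.
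\end{proof}

The case $n=2$ of this proof shows that no member of $\Mp(\tau_v)$ is generic for both signs. Since $\Ik_{S_v}$ is injective, there is just one $\la\pm1\ra$-generic member, which we call $\sigma_v^\pm$.

\begin{proof}[Proof of Theorem \ref{thm:cusp}]
Put $\Pi=\Ik_S(\sigma)$. Assume $(*)$, say with $\delta=1$, and suppose that $\Pi$ is not cuspidal. Then $\FJ_{-1}\Pi\neq0$ by Proposition \ref{prop:hyp}. Since $C\,\Ik_1\Pi=\FJ_{-1}\Pi$, the space $\Ik_1\Pi$ is not cuspidal either. Replacing $S$ by $S\oplus\la1\ra$ if necessary, we may assume that $n$ is even. Write $\Pi_v=A(p_1,\dots,p_m)$.

The coefficient $\mathcal W$ is nonzero on $\Pi$. It is the coefficient along $\exp\fr g_{>0}$ with character $\psi_{f_\HH}$, for the integral grading with $t=m+\frac12$ in the proof of Proposition \ref{prop:hyp}. So $f_\HH\in\WF(\Pi_v)$, and $p_i\leq n-1$ for all $i$.

On the other hand $\FJ_S\Pi\neq0$. Choose a polarization $W_1=Y\oplus Y^*$, and refine the grading attached to $S$ by giving $Y$ and $Y^*$ the degrees $\frac12$ and $-\frac12$. The new grading of $\fr g$ is integral. Its positive part is the sum of the old $\fr g_{\geq1}$, of $S_m\otimes Y$ and of $\Sym^2Y$. Unfolding the theta series shows that the coefficient of $\Pi$ along the first two summands, with character $\psi_{f_S}$, is nonzero. Expand it along $\Sym^2Y$. We obtain a nonzero coefficient with character $\psi_f$, where $f=f_S+f'$ and $f'\in\fr{sp}(W_1)$ has degree $-1$. Then $f\in\WF(\Pi_v)$ and $p(f)\geq n-1$. So $p_i\geq n-1$ for all $i$.

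Proposition \ref{prop:real} now gives
\[\Ik_{S_v}(\sigma_v)\simeq A(n-1,\dots,n-1)\simeq\Ik_{S_v}(\sigma_v^-).\]
Hence $\sigma_v\simeq\sigma_v^-$, which contradicts $(*)$.

For the converse assume that $(*)$ fails. The hypothesis on $S$ implies that $n\geq3$. By Proposition \ref{prop:res}(2) it suffices to show that every $\Pi_v$ is in the image of $R$. This is clear if $S_v$ is isotropic, since $\Ik_\HH=R$. Otherwise $v$ is real, $\delta S_v$ is positive definite for some sign $\delta$, and $\sigma_v=\sigma_v^{-\delta}$. By Proposition \ref{prop:real} we have $\Ik_\delta\sigma_v^{-\delta}\simeq A(1,\dots,1)\simeq\Ik_{-\delta}\sigma_v^\delta$. Thus $\Pi_v\simeq\Ik_{S'}(\sigma_v^\delta)$ with $S'$ indefinite, and we are in the previous case.
\end{proof}

To finish the proof of Theorem \ref{thm:fourier}, write $B=S\oplus\la a\ra$. The submodule in question is $\Ik_S(\sigma)$ with $\FJ_a\sigma\neq0$. If $\delta B_v$ is positive definite, then $\sigma_v$ is $\la\delta\ra$-generic, hence not $\la-\delta\ra$-generic. So $(*)$ holds.

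\section{Hilbert cusp forms}\label{sec:7}

We prove Corollary \ref{cor}. Let $m=1$, and let $F$, $\pi$, $n=2k+1$ and $(\epsilon_v)$ be as in Conjecture \ref{conj}. Let $\fr S$ be the set of finite places at which $\pi$ is in the discrete series. For real $v$ put $\delta_v=(-1)^k\epsilon_v$. By weak approximation there is a space $S$ of dimension $2k$ which is split at the places in $\fr S$ and such that $\delta_vS_v$ is positive definite for all real $v$. Put $\chi=\chi_{n,S}$ and $\tau=\pi\otimes\chi$. Then $\chi_v=1$ for $v\in\fr S$, and $\chi_v=\mathrm{sgn}^k$ for real $v$. Let $\sigma_v\in\Mp(\tau_v)$ have sign $\epsilon_v$ at finite places and $\delta_v$ at real places. We claim that
\begin{equation}\label{eq:identify}
\Ik_{S_v}(\sigma_v)\simeq\Mp_n(\pi_v^{\epsilon_v})\qquad\text{for all }v.
\end{equation}

For $v\in\fr S$ this is Theorem \ref{thm:main}(1). At the other finite places $\pi_v=\mu\times\mu^{-1}$, and the packet of $\pi_v\boxtimes\nu_n$ consists of the constituents of $(\mu\circ\det)\rtimes1$ \cite{Li}. That representation is irreducible and isomorphic to $\Mp_n(\pi_v^+)$ \cite[\S4]{Ya}. So \eqref{eq:identify} follows from (A2).

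Let $v$ be real, say with $\delta_v=1$. Then $\sigma_v=\fr D_{\kappa_v+1/2}$ is $\la1\ra$-generic. By Proposition \ref{prop:real}, $\Ik_1\Ik_{S_v}(\sigma_v)$ is a module $A_{\fr q}(\lambda)$ with compact Levi subgroup $U(n+1)$, and it is generic for a positive definite form. It is therefore the lowest weight module $\fr D_{\kappa_v+(n+1)/2}$. Take an automorphic $\Pi$ with component $\Ik_{S_v}(\sigma_v)$, so that $\Pi=\FJ_1\Ik_1\Pi$. The theta components of a holomorphic Jacobi form of weight $l$ and scalar index are holomorphic of weight $l-\frac12$. Applying this to the lowest weight vectors at $v$ in $\Ik_1\Pi$, we find that $\Pi_v\simeq\fr D_{\kappa_v+n/2}$. The case $\delta_v=-1$ is the complex conjugate of this one. This proves \eqref{eq:identify}.

At the finite places outside $\fr S$ we have $\varepsilon(\frac12,\tau_v)=\chi_v(-1)\varepsilon(\frac12,\pi_v)$, and at all other places $\tau_v\simeq\pi_v$. The product formula for $\chi(-1)$ gives $\varepsilon(\frac12,\tau)=(-1)^{k[F:\mathbb Q]}\varepsilon(\frac12,\pi)$. Consequently
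\[\varepsilon\bigl(\tfrac12,\tau\bigr)\prod_v\epsilon(\sigma_v)=\varepsilon\bigl(\tfrac12,\pi\bigr)\prod_v\epsilon_v.\]
Theorem \ref{thm:main} gives the conjectured multiplicity in the discrete spectrum. Condition $(*)$ holds at every real place, so this is also the multiplicity in the space of cusp forms. This proves Conjecture \ref{conj}. It implies Conjecture 1.3 of \cite{Ya} by \cite[Theorem 5.6]{Ya}. \qed

\end{document}
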